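\documentclass[a4paper,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\bif}{\mathrm{bif}}

\begin{document}

\title{Almost all connected hyperbolic Julia sets are carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every degree $d\geq 2$, almost all hyperbolic components of rational maps with connected Julia sets consist of maps whose Julia sets are Sierpi\'nski carpets. More precisely, consider the components in which every critical Fatou component is mapped to a critical one within $n$ steps. Their number is asymptotic to $\kappa_d\,d^{(2d-2)n}$, and the proportion of carpets among them tends to one. The proof combines a criterion for carpet Julia sets with a study of the maps that are typical for the bifurcation measure. In particular, we show that these maps satisfy the Collet--Eckmann condition.
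\end{abstract}

\maketitle

\section{Introduction}

A \emph{Sierpi\'nski carpet}, or simply a \emph{carpet}, is a locally connected and nowhere dense continuum in the Riemann sphere $\EC$ whose complementary components are Jordan domains with pairwise disjoint closures \cite{Why58}. Let $f$ be a rational map of degree $d\geq2$, with Julia set $J(f)$ and critical set $\Crit(f)$. The map $f$ is \emph{hyperbolic} if all its critical orbits converge to attracting cycles. The hyperbolic maps form an open subset of the moduli space $\MM_d$, whose components are the \emph{hyperbolic components}. The maps in one component have homeomorphic Julia sets. If these are connected, the component contains exactly one post-critically finite conjugacy class, its \emph{center} (see \cite{McM88}, \cite{Mil12}).

The first carpet Julia set is due to Milnor and Tan Lei \cite{Mil93}. Many more were found among McMullen maps (\cite{DLU05}, \cite{DP09}) and quadratic rational maps \cite{DFGJ14}. Yang \cite{Yan18} asked for a general way to recognize them, and gave a criterion for maps with a single fixed basin and a condition on local degrees. For post-critically finite maps, carpets have been characterized in terms of periodic arcs \cite{Pil94} and of expanding Thurston maps \cite{GZZ17}. The carpet components are also the subject of McMullen's boundedness conjecture, which Dudko and Luo \cite{DL25} proved for the components with $2d-2$ attracting cycles.

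These results decide the question for a given map or a given family. They leave open a more basic one: are carpets the exception or the rule? In this article we show that they are the rule, in every degree.

For a center $f$ and $c\in\Crit(f)$, the \emph{return time} of $c$ is the least $n\geq1$ such that $f^n(c)$ is critical. The \emph{depth} of $f$, and of its hyperbolic component, is the largest of these return times. There are only finitely many components of a given degree and depth. Throughout we put $N=2d-2$. Let $L(f)$ be the Lyapunov exponent of the measure of maximal entropy, and let $\mu_{\bif}=(dd^cL)^N$ be the \emph{bifurcation measure} on $\MM_d$, introduced in \cite{BB07}. Its total mass $m_d$ is positive and finite.

\begin{thmx}\label{thm:main}
Let $d\geq2$. Let $H_d(n)$ be the number of hyperbolic components in $\MM_d$ with connected Julia sets and depth at most $n$, and let $S_d(n)$ be the number of those whose Julia sets are Sierpi\'nski carpets. Then, as $n\to\infty$,
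\[
S_d(n)\sim H_d(n)\sim\kappa_d\,d^{(2d-2)n},\qquad\text{where }\ \kappa_d=\frac{m_d}{N!}\Big(\frac{Nd}{d-1}\Big)^N .
\]
In particular, $S_d(n)/H_d(n)\to1$.
\end{thmx}

The same holds separately for each pattern of critical orbits. Label the critical points $c_1,\dots,c_N$, repeating them according to multiplicity. Let $\sigma$ be any self-map of $\{1,\dots,N\}$, let $\bn=(n_1,\dots,n_N)$ and put $|\bn|=\sum n_j$. A labelled center has \emph{type} $(\sigma,\bn)$ if, for every $j$, the point $c_j$ has return time $n_j$ and $f^{n_j}(c_j)=c_{\sigma(j)}$.

\begin{thmx}\label{thm:type}
Let $d\geq2$ and $\delta>0$. The following hold as $n\to\infty$, uniformly in all types $(\sigma,\bn)$ with $\delta n\leq n_j\leq n$ for every $j$.
\begin{enumerate}
\item There are $(m_d+o(1))\,d^{|\bn|}$ conjugacy classes of labelled centers of type $(\sigma,\bn)$.
\item All but $o(d^{|\bn|})$ of them have carpet Julia sets.
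\item These carpet centers equidistribute in $\MM_d$ to $\mu_{\bif}/m_d$.
\end{enumerate}
\end{thmx}

The case $\sigma=\mathrm{id}$ is that of $2d-2$ attracting cycles. By \cite[Theorem A]{DL25}, such a component is bounded in $\MM_d$ if its Julia sets are carpets. Hence we have the following consequence.

\begin{cor}
Among the hyperbolic components with $2d-2$ attracting cycles of given periods $n_1,\dots,n_N\in[\delta n,n]$, the proportion of those that are bounded in $\MM_d$ tends to $1$ as $n\to\infty$.
\end{cor}

Hyperbolic components were counted by Kiwi and Rees \cite{KR13} in degree two. For $\sigma=\mathrm{id}$, the count and the equidistribution of the centers in all degrees are due to Gauthier, Okuyama and Vigny \cite{GOV19}, with an exponential error term and without our restriction on the periods. These works do not concern the topology of the Julia sets. Our proof does not use them, and it gives no rate of convergence.

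The topological input is a criterion which puts no restriction on the periods or on the local degrees. Distances and norms of derivatives are taken on the round unit sphere. A \emph{cluster} of a center is a connected component of the union of the closures of its periodic Fatou components.

\begin{thmx}\label{thm:crit}
Let $f$ be a center and let $r>0$ satisfy $r\max\|Df\|<1$. Consider the following conditions:
\begin{enumerate}
\item There is $k\geq1$ such that, for every closed disk $D$ of radius $r$, all components of $f^{-k}(D)$ have diameter less than $r/10$;
\item Any two distinct attracting periodic points $x,y$ of $f$ satisfy $\dist(f^i(x),f^i(y))>r/2$ for some $i\geq0$.
\end{enumerate}
If \textup{(a)} holds, then all Fatou components are Jordan domains and all clusters have diameter at most $r/2$. Moreover, $J(f)$ is then a carpet unless some cluster contains two periodic Fatou components. In particular, \textup{(a)} and \textup{(b)} imply that $J(f)$ is a carpet.
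\end{thmx}

Condition (a) is open, and it makes sense for a map with no Fatou set. We shall verify it at almost every point of the support of $\mu_{\bif}$, and so at all nearby centers at once. This comes from the next result.

\begin{thmx}\label{thm:CE}
For $\mu_{\bif}$-almost every $f$ we have $J(f)=\EC$, and every critical value $v$ of $f$ satisfies
\[
\liminf_{t\to\infty}\frac1t\log\|Df^t(v)\|\geq\frac12\log d .
\]
\end{thmx}

De Th\'elin, Gauthier and Vigny \cite{DGV21} proved such a growth estimate for almost every parameter with respect to the trace measure of the bifurcation current of one critical point. Collet--Eckmann maps in the support of $\mu_{\bif}$ were studied in \cite{AGMV19}.

Let us explain the idea of Theorem \ref{thm:main}. With respect to $\mu_{\bif}$, the critical orbits behave like independent random orbits. Thus they are expanding, and no two segments of them stay close for long. Near a typical map, the positions of the critical orbits at a late time can be prescribed freely, so the orbits can be closed up without disturbing their long initial parts. The centers obtained in this way are carpets by Theorem \ref{thm:crit}. Their number matches an upper bound for the number of all centers, which comes from intersection theory.

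The article is organized as follows. In \S\ref{sec:crit} we prove Theorem \ref{thm:crit} and give two examples. In \S\ref{sec:typ} we establish the upper bound and the properties of typical maps, including Theorem \ref{thm:CE}. In \S\ref{sec:count} we construct and count the carpet centers, and prove Theorems \ref{thm:main} and \ref{thm:type}.

\section{Proof of the criterion and some examples}\label{sec:crit}

\subsection{Proof of the criterion}

The Julia set of a center is connected, locally connected and nowhere dense. Each periodic Fatou component is a disk containing one attracting periodic point. Its B\"ottcher parametrization extends continuously to the closed unit disk, and $f$ maps closed internal rays homeomorphically onto closed internal rays. See \cite{Mil06} for these facts. The last two steps below are the usual ones (compare \cite{Yan18}).

\begin{proof}[Proof of Theorem \ref{thm:crit}]
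Assume (a). For a path $\gamma$, let $\nu(\gamma)$ be the least number of consecutive subpaths of diameter at most $r/2$ into which $\gamma$ can be cut. If the image under $f^k$ of a subpath has diameter at most $r/2$, then the subpath itself has diameter less than $r/10$. Hence
\[
\nu(\gamma)\leq\big\lceil\nu(f^k\circ\gamma)/5\big\rceil .
\]
It follows that $\nu(\gamma)=1$ whenever $\nu(f^i\circ\gamma)$ is bounded in $i$. By uniform continuity, $\nu$ is bounded on the closed internal rays of the periodic components. Any two points of a cluster are joined by a path made of finitely many such rays, and all images of this path are made of the same number of rays. So every cluster has diameter at most $r/2$.

Let $U$ be a periodic Fatou component with attracting point $x$, and let $D_i$ be the closed disk of radius $r/2$ about $f^i(x)$. Suppose that two internal rays of $U$ land at the same point. They form a Jordan curve $\gamma$ with $f^i(\gamma)\subset D_i$ for all $i$. Let $W$ be the side of $\gamma$ contained in $D_0$. If $f^i(W)\subset D_i$, then $f^{i+1}(W)$ lies in the disk of radius $1/2$ about $f^{i+1}(x)$, and the maximum principle gives $f^{i+1}(W)\subset D_{i+1}$. So $W$ is in the Fatou set. However, $W$ contains a sector of $U$. The rays of this sector cannot all land at one point, so $W$ meets $J(f)$. This contradiction shows that $U$ is a Jordan domain.

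If $V$ is a Jordan domain with no critical value on its boundary, then the components of $f^{-1}(V)$ are bounded by disjoint Jordan curves and have disjoint closures. All Fatou components are simply connected, so by induction they are all Jordan domains. Moreover, two distinct Fatou components with intersecting closures have distinct images, again with intersecting closures. After finitely many steps both images are periodic, and they lie in one cluster. If this never happens, $J(f)$ is a carpet.

Finally, $f$ maps clusters into clusters. So two attracting periodic points in one cluster violate (b).
\end{proof}

\subsection{Two examples}

\begin{exam}
The map $z\mapsto z^2$ satisfies (b) for all small $r$, and its Julia set is a circle. So (a) cannot be dropped from Theorem \ref{thm:crit}.
\end{exam}

\begin{exam}
Let $d=2$, $\sigma=\mathrm{id}$ and $n_1=1$. The centers of this type are polynomials, and none of them is a carpet, however large $n_2$ is. So Theorem \ref{thm:type} needs some lower bound on each $n_j$.
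\end{exam}

\section{Typical maps for the bifurcation measure}\label{sec:typ}

We use the Bedford--Taylor product of positive closed $(1,1)$-currents with continuous local potentials. It is continuous under locally uniform convergence of the potentials, satisfies the Chern--Levine--Nirenberg inequality, and puts no mass on proper analytic subsets \cite[Chapter III]{Dem}. We normalize $dd^c\log|z|=\delta_0$, and write $\omega$ for the spherical area form of mass one.

\subsection{The parameter space and an upper bound}

Let $\Lambda$ be the variety of all $\lambda=(f_\lambda,c_1,\dots,c_N)$, where $f_\lambda$ has degree $d$, fixes $0,1,\infty$, and has critical divisor $\sum c_j$. It is finite and flat over the smooth $N$-dimensional variety of the maps fixing $0,1,\infty$. Hence it has pure dimension $N$. Let $\Lambda^\circ$ be the smooth dense Zariski open subset on which the critical points are simple, no critical value is critical, and $f_\lambda$ commutes with no M\"obius map other than the identity.

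A hyperbolic map has $d+1$ distinct fixed points, so every labelled center is represented in $\Lambda$. One that is represented in $\Lambda^\circ$ has exactly $d^3-d$ representatives. Put
\[
a_{j,t}(\lambda)=f_\lambda^t(c_j(\lambda)),\qquad\hat f(\lambda,z)=(\lambda,f_\lambda(z)).
\]

Let $F_\lambda$ be a homogeneous lift of $f_\lambda$ whose resultant has modulus one, and let $\|F_\lambda\|$ be the Euclidean norm of its coefficients. For a suitable constant $C$, the function $\rho=\log\|F_\lambda\|+C$ is proper on $\Lambda$ and at least $1$. The form $\beta=dd^c\rho$ is the pull-back of the Fubini--Study form of $\PP^{2d+1}$, and is K\"ahler on $\Lambda^\circ$. Define
\[
v(\lambda,[Z])=\frac1d\log\|F_\lambda(Z)\|-\log\|Z\|,\qquad g=\sum_{k\geq0}d^{-k}\,v\circ\hat f^k .
\]
Then $dd^cv=d^{-1}\hat f^*\omega-\omega$. The usual resultant inequality gives $|v|\leq C\rho$, so $|g|\leq C\rho$. The series shows that $g$ is locally H\"older continuous. The measure of maximal entropy of $f_\lambda$ is $\mu_\lambda=\omega+dd^cg(\lambda,\cdot)$. The \emph{bifurcation current} of $c_j$ is the positive closed current
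\begin{equation}\label{eq:T}
T_j=d^{-t}\big(a_{j,t}^*\omega+dd^c\,g(\lambda,a_{j,t}(\lambda))\big),
\end{equation}
which does not depend on $t\geq0$. Since $(a_{j,t}^*\omega)^2=0$, we have $T_j\wedge T_j=0$. We set
\[
\mu=T_1\wedge\dots\wedge T_N ,
\]
computed on a resolution of the singularities of $\Lambda$. This measure is carried by $\Lambda^\circ$. By \cite{DeM03} we have $dd^cL=\sum T_j$, so $N!\,\mu$ is the pull-back of $\mu_{\bif}$. Hence $\|\mu\|=(d^3-d)m_d$, and this is positive by \cite{BB07}.

The next estimate is of the kind used in \cite{GV} to compare degrees with masses of currents.

\begin{prop}\label{prop:upper}
The mass $\|\mu\|$ is finite. Let each of $b_1,\dots,b_N:\Lambda\to\EC$ be a constant or one of the marked critical points. Then the system $a_{j,n_j}=b_j$, $1\leq j\leq N$, has at most
\[
d^{|\bn|}\big(\|\mu\|+C\,d^{-\min n_j}\big)
\]
isolated solutions in $\Lambda$, where $C$ depends only on $d$.
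\end{prop}

\begin{proof}
The diagonal is a hyperplane section of $\EC\times\EC\subset\PP^3$. So the solution set is the preimage of a product of hyperplanes under a morphism $\Lambda\to(\PP^3)^N$. Isolated solutions persist when the hyperplanes are perturbed. Their number is therefore at most the number for generic hyperplanes, which by Crofton's formula equals
\begin{equation}\label{eq:crofton}
\int_\Lambda\bigwedge_{j}\big(a_{j,n_j}^*\omega+b_j^*\omega\big).
\end{equation}

We now work on the resolution. Put $\omega_{j,t}=d^{-t}a_{j,t}^*\omega$. By \eqref{eq:T}, for $t\leq t'$ we have $\omega_{j,t}-\omega_{j,t'}=dd^cw$ with $|w|\leq Cd^{-t}\rho$. Let $S$ be a product of $N-1$ forms chosen among $\beta$ and the $\omega_{j,t}$. Let $\chi_R=\chi(\rho/R)$, where $\chi$ is a smooth cut-off equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Stokes' formula for $(3R-\rho)_+\,d^c\rho\wedge S$ gives
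\[
\int_{\rho\leq2R}d\rho\wedge d^c\rho\wedge S\leq3R\int\beta\wedge S .
\]
Since $dd^c\chi_R=R^{-1}\chi'\beta+R^{-2}\chi''d\rho\wedge d^c\rho$, we obtain, uniformly in $R$,
\begin{equation}\label{eq:mass}
\Big|\int\chi_R\,(\omega_{j,t}-\omega_{j,t'})\wedge S\Big|=\Big|\int w\,dd^c\chi_R\wedge S\Big|\leq Cd^{-t}\int\beta\wedge S .
\end{equation}
The finitely many products of $N$ forms among $\beta$ and the $\omega_{j,0}$ have finite mass, because these forms are algebraic pull-backs of Fubini--Study forms. By \eqref{eq:mass} and induction on the number of factors with $t>0$, all products of $N$ forms among $\beta$ and the $\omega_{j,t}$ have uniformly bounded mass. In particular $\|\mu\|<\infty$, and the terms of \eqref{eq:crofton} containing some $b_j^*\omega$ contribute $O(d^{|\bn|-\min n_j})$. For the remaining term, \eqref{eq:mass} gives
\[
\int\chi_R\bigwedge_j\omega_{j,n_j}\leq\int\chi_R\bigwedge_j\omega_{j,t}+Cd^{-\min n_j}\qquad(t\geq\max n_j).
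\]
Let $t\to\infty$ and then $R\to\infty$.
\end{proof}

\subsection{Independence of the critical orbits}

Fix a closed coordinate ball $B\subset\Lambda^\circ$. In this subsection the constants may depend on $B$. Consider two orbit points $y=a_{i,s}$ and $z=a_{j,t}$, where either $i\neq j$, or $i=j$ and $s\leq t$. Define their \emph{gap} by
\[
G=t\quad\text{if }i\neq j,\qquad\qquad G=t-s\quad\text{if }i=j .
\]
The following lemma says that $z$ is almost distributed according to $\mu_\lambda$, even when $\lambda$ and $y$ are known. It is close in spirit to the mixing property of the bifurcation measure in \cite{DT23}, and the proof uses the same kind of integration by parts.

\begin{lem}\label{lem:mix}
There are $C>0$ and $\theta<1$ such that, for every real $C^2$ function $\varphi$ on $\Lambda^\circ\times\EC\times\EC$ supported over $B$,
\[
\Big|\int\varphi(\lambda,y(\lambda),z(\lambda))\,d\mu(\lambda)-\iint\varphi(\lambda,y(\lambda),\zeta)\,d\mu_\lambda(\zeta)\,d\mu(\lambda)\Big|\leq C\theta^G\|\varphi\|_{C^2}.
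\]
\end{lem}

\begin{proof}
Assume $\|\varphi\|_{C^2}=1$. Let $S=\bigwedge_{l\neq j}T_l$ and $\Theta=\beta+y^*\omega$. Integrating \eqref{eq:T} by parts against a cut-off function, and using $T_i\wedge S=0$ when $i\neq j$, we get
\begin{equation}\label{eq:masses}
\int_Bz^*\omega\wedge S\leq Cd^t,\qquad\int_B\Theta\wedge S\leq Cd^{t-G}.
\end{equation}
For $q\geq0$, let $M_q\varphi$ be the integral of $\varphi$ in its last variable against the probability form $d^{-q}(f_\lambda^q)^*\omega$. The derivatives of $\hat f^q$ of order at most three grow at most exponentially over $B$. Also $\mu_\lambda-d^{-q}(f_\lambda^q)^*\omega=d^{-q}dd^c\,g(\lambda,f_\lambda^q(\cdot))$. Hence there is $A>1$ such that
\begin{equation}\label{eq:M}
\|M_q\varphi\|_{C^2}\leq CA^q,\qquad\Big|M_q\varphi-\int\varphi\,d\mu_\lambda\Big|\leq Cd^{-q}.
\end{equation}
It remains to estimate $\int\varphi_0\circ\iota\,d\mu$, where $\varphi_0=\varphi-M_q\varphi$ and $\iota(\lambda)=(\lambda,y(\lambda),z(\lambda))$.

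We have $\pm dd^c(\varphi_0\circ\iota)\leq C(z^*\omega+A^q\Theta)$. Apply \eqref{eq:T} at time $t+q$ to $\mu=T_j\wedge S$, and integrate by parts. By \eqref{eq:masses},
\[
\int\varphi_0\circ\iota\,d\mu=d^{-t}\int\iota^*\alpha\wedge S+O(d^{-q}+A^qd^{-G}),\qquad\alpha=\varphi_0\,d^{-q}(\hat f^q)^*\omega .
\]
Here $\hat f^q$ acts on the first and last variables. The form $\alpha$ has integral zero on each sphere $\{(\lambda,y)\}\times\EC$. So its restriction to this sphere is the $dd^c$ of its Green potential $h(\lambda,y,\cdot)$. The Green kernel is integrable and invariant under rotations, so after increasing $A$ we have $\|h\|_{C^2}\leq CA^q$. The function $h$ is supported over $B$, and hence $\int dd^c(h\circ\iota)\wedge S=0$.

The form $\alpha-dd^ch$ has norm at most $CA^q$ and vanishes on those spheres. By the Cauchy--Schwarz inequality, for $0<\epsilon\leq1$,
\[
\pm\,\iota^*(\alpha-dd^ch)\leq CA^q\big(\epsilon\,z^*\omega+\epsilon^{-1}\Theta\big).
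\]
Take $\epsilon=d^{-G/2}$ and use \eqref{eq:masses}. The total error is $O(d^{-q}+A^qd^{-G/2})$. Now let $q$ be the integer part of a small fixed multiple of $G$.
\end{proof}

\subsection{The critical orbits of a typical map}

From now on we write $m=m(n)=\lceil n^{9/10}\rceil$.

\begin{prop}\label{prop:typ}
For $\mu$-almost every $\lambda$ there are $C,p,r_0>0$ such that $f=f_\lambda$ and the points $z_{j,t}=a_{j,t}(\lambda)$ have the following properties.
\begin{enumerate}
\item The points $z_{j,t}$, with $1\leq j\leq N$ and $t\geq0$, are pairwise distinct. For $t\geq1$ we have $\dist(z_{j,t},\Crit(f))\geq t^{-p}/C$.
\item For $1\leq s\leq t$ we have $\|Df^{t-s}(z_{j,s})\|\geq d^{(t-s)/2}\exp(-Ct^{3/4})$.
\item Let $n$ be large, $0\leq s\leq n$ and $m\leq t\leq n$. If $i\neq j$ or $|t-s|\geq m$, then $\dist(z_{i,s+u},z_{j,t+u})>r_0$ for some $0\leq u\leq\sqrt n$.
\end{enumerate}
\end{prop}

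\begin{proof}
It is enough to consider a small ball $B_0$ in the interior of a ball $B$ as above. Let $\chi_0\geq0$ be a smooth function supported in $B$ and equal to $1$ on $B_0$.

(a) Since $g$ is H\"older continuous, there is $\gamma\in(0,1]$ such that every disk of radius $\epsilon$ has $\mu_\lambda$-measure at most $C\epsilon^\gamma$. Apply Lemma \ref{lem:mix} to the product of $\chi_0$ and a bump function of $\dist(y,z)/\epsilon$. This gives
\begin{equation}\label{eq:near}
\mu\{\lambda\in B_0:\dist(a_{i,s},a_{j,t})<\epsilon\}\leq C\epsilon^\gamma+C\epsilon^{-2}\theta^G .
\end{equation}
A relation $a_{i,s}=a_{j,t}$ with $(i,s)\neq(j,t)$ implies relations of the same kind with arbitrarily large gap. So it holds only on a null set. Next take $s=0$ and $\epsilon=t^{-p}$ with $p=2/\gamma$. The right side of \eqref{eq:near} is then summable in $t$, and the Borel--Cantelli lemma proves (a).

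(b) Fix $j$. For $u\geq1$ let
\[
\varphi_u(\lambda,\zeta)=\tfrac12\log\big(\|Df_\lambda(\zeta)\|^2+u^{-4p}\big).
\]
Over $B$ we have $|\varphi_u|\leq C\log(u+1)$ and $\|\varphi_u\|_{C^2}\leq Cu^{8p}$. Moreover
\[
\int\varphi_u\,d\mu_\lambda\geq L(f_\lambda)\geq\tfrac12\log d ,
\]
where the second inequality is Ruelle's inequality for a measure of entropy $\log d$. Choose $q=q(u)=O(\log(u+1))$ so that the second error in \eqref{eq:M}, for $\varphi_u$, is $O(u^{-2})$. Then $Y_u=\varphi_u-M_q\varphi_u$ satisfies
\[
|Y_u|\leq C\log(u+1),\qquad\|Y_u\|_{C^2}\leq Cu^C,\qquad\Big|\int Y_u\,d\mu_\lambda\Big|\leq Cu^{-2}.
\]
Put $X_u(\lambda)=Y_u(\lambda,a_{j,u}(\lambda))$. For $s<t$, Lemma \ref{lem:mix} gives
\[
\Big|\int\chi_0X_sX_t\,d\mu\Big|\leq Ct^C\theta^{t-s}+Ct^{-2}\log t .
\]
We use this when $t-s$ exceeds a large multiple of $\log t$, and the trivial bound otherwise. Thus
\[
\int\chi_0\,(X_1+\dots+X_T)^2\,d\mu=O(T\log^3T).
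\]
By Chebyshev's inequality and the Borel--Cantelli lemma, almost everywhere on $B_0$ we have $X_1+\dots+X_T=O(T^{3/4})$ along the cubes $T=l^3$. Between two consecutive cubes there are $O(T^{2/3})$ terms, each of size $O(\log T)$. So the bound holds for all $T$.

The critical points are simple, so (a) gives $\log\|Df(z_{j,u})\|=\varphi_u(\lambda,z_{j,u})+O(u^{-2})$. Hence $\log\|Df(z_{j,u})\|\geq X_u+\frac12\log d-O(u^{-2})$. Summing over $s\leq u<t$ proves (b).

(c) On $\Lambda^\circ$ all local degrees of $f_\lambda^2$ are at most two. So there is $r_0>0$ such that, for $\lambda\in B$, the map $f_\lambda^2$ is at most two-to-one on every disk of radius $2r_0$. Since $f_\lambda^*\mu_\lambda=d\,\mu_\lambda$, a Borel subset $E$ of such a disk satisfies $\mu_\lambda(E)\leq2d^{-2}\mu_\lambda(f_\lambda^2(E))\leq\frac12\mu_\lambda(f_\lambda^2(E))$. Therefore, for every $y$,
\[
\mu_\lambda\{\zeta:\dist(f_\lambda^u(y),f_\lambda^u(\zeta))<2r_0\text{ for }0\leq u\leq\sqrt n\}\leq2^{-\lfloor\sqrt n/2\rfloor}.
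\]
Let $0\leq\chi\leq1$ be a smooth function on $\EC\times\EC$, equal to $1$ at distance at most $r_0$ and to $0$ at distance at least $2r_0$. Apply Lemma \ref{lem:mix} to
\[
\chi_0(\lambda)\prod_{0\leq u\leq\sqrt n}\chi\big(f_\lambda^u(y),f_\lambda^u(z)\big),
\]
whose $C^2$ norm is at most $C^{\sqrt n}$. If $i=j$ and $s>t$, we first exchange the two points. The gap is at least $m$ in all cases. So (c) fails for given $i,j,s,t,n$ on a subset of $B_0$ of measure $O(2^{-\sqrt n/2}+C^{\sqrt n}\theta^m)$. This is summable over all the indices, and (c) follows.
\end{proof}

We call $\lambda\in\Lambda^\circ$ \emph{typical} if it satisfies Proposition \ref{prop:typ}. By (b) with $s=1$, the derivatives along all critical orbits of a typical map grow exponentially. Thus it is a \emph{Collet--Eckmann map}. We need the following facts about a map $f$ with such growth at every critical value.
\begin{itemize}
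\item[(F1)] The map $f$ has no rotation domains, and $J(f)=\EC$. There are $r_1>0$ and $\xi<1$ such that, for large $k$, all components of the preimage under $f^k$ of any disk of radius $r_1$ have diameter at most $\xi^k$ (see \cite{GS98}, \cite{PRS03}).
\item[(F2)] If $f$ has a measurable invariant line field on a set of positive area, then $f$ is a Latt\`es map (see \cite{Hai01}, \cite{GS09}).
\end{itemize}
Theorem \ref{thm:CE} now follows from Proposition \ref{prop:typ}(b) and (F1).

\begin{cor}\label{cor:open}
Let $\lambda_0$ be typical. There are $r\leq r_0$ and a neighborhood of $\lambda_0$ on which $r\max\|Df_\lambda\|<1$ and condition \textup{(a)} of Theorem \ref{thm:crit} holds.
\end{cor}

\begin{proof}
By (F1), both conditions hold at $\lambda_0$ for some small $r$ and large $k$. Suppose that (a) fails for these $r$ and $k$ along a sequence tending to $\lambda_0$. A Hausdorff limit of offending components is a continuum of diameter at least $r/10$, which $f_{\lambda_0}^k$ maps into a closed disk of radius $r$. This is impossible.
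\end{proof}

\subsection{Transversality}

Let $\lambda_0$ be typical, and put $f=f_{\lambda_0}$ and $v_j=f(c_j)$. A tangent vector to $\Lambda^\circ$ at $\lambda_0$ is a holomorphic section $\dot f$ of $f^*T\EC$ vanishing at $0,1,\infty$. Define
\begin{equation}\label{eq:tau}
\tau_j(\dot f)=\dot f(c_j)+\sum_{u\geq1}\big(Df^u(v_j)\big)^{-1}\dot f(z_{j,u})\ \in T_{v_j}\EC .
\end{equation}
The series converges by Proposition \ref{prop:typ}(b). The next lemma and its method are known (see \cite{Lev14}, \cite{AGMV19}). We include a proof of the form that we need.

\begin{lem}\label{lem:trans}
The linear map $\tau=(\tau_1,\dots,\tau_N)$ is invertible.
\end{lem}

\begin{proof}
Suppose that $\sum b_j\tau_j=0$ for some covectors $b_j$ at $v_j$. For a vector field $X$, put
\[
I(X)=\sum_j\sum_{k\geq0}b_j\big(((f^k)^*X)(v_j)\big).
\]
On continuous fields, $I$ is given by a summable family of covectors at the distinct points $z_{j,t}$, $t\geq1$. None of these points is $0$, $1$ or $\infty$. The Cauchy--Pompeiu kernel
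\[
\frac{z(z-1)}{w(w-1)(w-z)}
\]
has $L^1$ norm $O(1+|z|^2)$ in $w$. Hence there is an integrable quadratic differential $Q$ such that $I(X)=\int Q\,\bar\partial X$ for all smooth fields $X$ vanishing at $0,1,\infty$.

For a tangent vector $\dot f$, the field $e=(Df)^{-1}\dot f$ is meromorphic, has at most simple poles at the $c_j$, and vanishes at $0,1,\infty$. If all $\dot f(c_j)$ vanish, then $e$ is holomorphic and hence zero. So by dimension the values $\dot f(c_j)$ can be prescribed arbitrarily.

Let $X$ be smooth, zero at $0,1,\infty$, and holomorphic near the critical values. Choose $\dot f$ with $\dot f(c_j)=X(v_j)$. Then $X'=f^*X-e$ is smooth, vanishes at $0,1,\infty$, and satisfies $\bar\partial X'=f^*\bar\partial X$. Moreover
\[
I(X')=I(X)-\sum_jb_j(X(v_j))-I(e)=I(X)-\sum_jb_j\tau_j(\dot f)=I(X).
\]
Here $\bar\partial X$ can be any smooth Beltrami form vanishing near the critical values. Therefore $f_*Q=Q$.

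Since $\int|f_*Q|=\int|Q|$, there is no cancellation in the sum defining $f_*Q$. So the set $\{Q\neq0\}$ is forward invariant up to a null set, and $f$ preserves the line field $\overline Q/|Q|$ on it. If $Q\neq0$, this line field extends by pull-back to an invariant line field, and $f$ is a Latt\`es map by (F2). But the critical orbits of $f$ are infinite. Thus $Q=0$, all the covectors defining $I$ vanish, and every $b_j$ is zero.
\end{proof}

\section{Proofs of the counting theorems}\label{sec:count}

Fix $\delta>0$ and a sequence of types $(\sigma,\bn)$ with $\delta n\leq n_j\leq n$, where $n\to\infty$. Let $Z^*(\sigma,\bn)$ be the set of $\lambda\in\Lambda^\circ$ that are centers of type $(\sigma,\bn)$ with carpet Julia sets. Recall that $m=\lceil n^{9/10}\rceil$, and put
\[
t_j=n_j-m,\qquad K=\exp(n^{4/5}),\qquad\epsilon=K^{-8},\qquad\eta=\tfrac1{10}\delta\log d,
\]
\[
\Phi=(a_{1,t_1},\dots,a_{N,t_N}):\Lambda^\circ\to\EC^N .
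\]
A \emph{polydisk} in $\EC^N$ is a product of spherical disks of equal radii.

\subsection{The carpets near a typical map}

In this subsection $\lambda_0$ is typical, $f=f_{\lambda_0}$ and $z_{j,s}=a_{j,s}(\lambda_0)$. The constants may depend on $\lambda_0$, and $n$ is large in terms of $\lambda_0$. We use a fixed holomorphic coordinate near $\lambda_0$. A \emph{chart} at a point of $\EC$ is a rotation of the sphere taking this point to $0$. The first lemma is a version of the large scale condition of \cite{AGMV19}.

\begin{lem}\label{lem:section}
There is a holomorphic map $\psi$ from the polydisk of radius $\epsilon$ about $\Phi(\lambda_0)$ to $\Lambda^\circ$, with $\Phi\circ\psi=\mathrm{id}$ and $\psi(\Phi(\lambda_0))=\lambda_0$. Every $\lambda$ in its image satisfies
\begin{equation}\label{eq:follow}
|\lambda-\lambda_0|\leq e^{-\eta n},\qquad\dist(a_{j,s}(\lambda),z_{j,s})\leq1/K\quad(0\leq s\leq t_j).
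\end{equation}
\end{lem}

\begin{proof}
Fix $j$ and write $t=t_j$. In charts at $z_{j,u}$ and $z_{j,u+1}$, the map $f_\lambda$ has the form $\zeta\mapsto b_u\zeta+R_u(\lambda,\zeta)$, where uniformly in $u$
\[
R_u=O(|\lambda-\lambda_0|+|\zeta|^2),\qquad\partial_\zeta R_u=O(|\lambda-\lambda_0|+|\zeta|).
\]
Put $B_{s,s'}=b_s\cdots b_{s'-1}$. By Proposition \ref{prop:typ}(b),
\[
|B_{s,s'}|^{-1}\leq Kd^{-(s'-s)/2}\qquad(1\leq s\leq s'\leq n).
\]
A sequence $\zeta_1,\dots,\zeta_{t-1},\zeta_t=x$ near $0$ represents an orbit of $f_\lambda$ if and only if
\begin{equation}\label{eq:orbit}
\zeta_s=\frac{x}{B_{s,t}}-\sum_{u=s}^{t-1}\frac{R_u(\lambda,\zeta_u)}{B_{s,u+1}}\qquad(1\leq s<t).
\end{equation}
Suppose that $|\lambda-\lambda_0|\leq K^{-3}$ and $|x|\leq K^{-3}$. On the ball $\max|\zeta_s|\leq K^{-3/2}$, the right side of \eqref{eq:orbit} has size $O(K^{-2})$ and Lipschitz constant $O(K^{-1/2})$. So there is a unique solution $\zeta_s(\lambda,x)=O(K^{-2})$, and it is holomorphic in $(\lambda,x)$.

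Let $H_j(\lambda,x)$ be the difference between $a_{j,1}(\lambda)$, read in the chart at $z_{j,1}$, and $\zeta_1(\lambda,x)$. If $H_j(\lambda,x)=0$, then the orbit of $c_j(\lambda)$ is given by the $\zeta_s$ and arrives at $x$ at time $t$. For $\lambda=\lambda_0$ we have $\zeta_{u+1}=b_u\zeta_u(1+O(1/K))$. Hence
\[
|H_j(\lambda_0,x)|\leq2|x|/|B_{1,t}|\leq e^{-2\eta n}.
\]
Differentiating \eqref{eq:orbit} shows that $\partial_\lambda H_j(\lambda_0,0)$ is a partial sum of the series \eqref{eq:tau}, so it tends to $\tau_j$. By Cauchy's estimates, the second derivatives of $H_j$ are $O(K^6)$. Therefore $\partial_\lambda H_j=\tau_j+o(1)$ uniformly for $|\lambda-\lambda_0|\leq K^{-7}$ and $|x|\leq K^{-7}$.

Now let $x=(x_1,\dots,x_N)$ with $|x_j|\leq K^{-7}$, and put $H(\lambda,x)=(H_j(\lambda,x_j))_j$. By Lemma \ref{lem:trans}, the map $\lambda\mapsto\lambda-\tau^{-1}H(\lambda,x)$ is a contraction of the ball $|\lambda-\lambda_0|\leq K^{-7}$. Its fixed point $\psi(x)$ is holomorphic in $x$ and lies within $O(e^{-2\eta n})$ of $\lambda_0$. It has all the stated properties.
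\end{proof}

\begin{lem}\label{lem:pre}
Let $c\in\Crit(f)$. Every $w\in f^{-m}(c)$ satisfies $\|Df^m(w)\|\geq m^{-p}/C$. For every $C^2$ function $\chi$ on $\EC$,
\[
\Big|d^{-m}\sum_{f^m(w)=c}\chi(w)-\int\chi\,d\mu_{\lambda_0}\Big|\leq Cd^{-m/2}\|\chi\|_{C^2}.
\]
\end{lem}

\begin{proof}
By Proposition \ref{prop:typ}(a), a disk $D$ of radius comparable to $m^{-p}$ about $c$ contains no critical value of $f^m$. The $d^m$ inverse branches $h$ on $D$ are univalent and omit $c_1$ and $c_2$. Univalent maps of the unit disk that omit two given points form a normal family. So $\|Dh\|\leq Cm^p$ on the half of $D$, which is the first assertion.

By Koebe's theorem, on a concentric disk $D'$ of comparable radius we have $\diam h(D')\leq C\,\omega(h(D))^{1/2}$. The sets $h(D)$ are disjoint, so $\sum_h\diam h(D')\leq Cd^{m/2}$. Choose a smooth probability form $\omega'=\omega+dd^cu$ supported in $D'$, with $|u|\leq Cm^{2p}$. Then the average of $\chi$ over $f^{-m}(c)$ differs from $\int\chi\,d^{-m}(f^m)^*\omega'$ by $O(d^{-m/2}\|\chi\|_{C^1})$. It remains to note that
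\[
d^{-m}(f^m)^*\omega'-\mu_{\lambda_0}=d^{-m}dd^c\big((u-g(\lambda_0,\cdot))\circ f^m\big).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:carpet}
Let $w=(w_1,\dots,w_N)$ lie in the polydisk of radius $\epsilon/2$ about $\Phi(\lambda_0)$, and suppose that $f^m(w_j)=c_{\sigma(j)}(\lambda_0)$ for every $j$. Then there is a point $x$ with $\dist(x_j,w_j)=O(e^{-\eta n/2})$ for all $j$ and $\psi(x)\in Z^*(\sigma,\bn)$. Different points $w$ give different points $x$.
\end{lem}

\begin{proof}
Use charts at $w_j$ and at $c_{\sigma(j)}(\lambda_0)$. For $\max|x_j|\leq3e^{-\eta n/2}$, by \eqref{eq:follow} and Lemma \ref{lem:pre},
\[
f_{\psi(x)}^m(x_j)-c_{\sigma(j)}(\psi(x))=\beta_jx_j+O(C^me^{-\eta n}),\qquad|\beta_j|\geq m^{-p}/C .
\]
Since $m=o(n)$, Brouwer's theorem gives a common zero $x$ of these $N$ functions with $\max|x_j|\leq e^{-\eta n/2}$. We also have $f^m(x_j)=\beta_jx_j+O(C^m|x_j|^2)$, so $w_j$ is the only point of $f^{-m}(c_{\sigma(j)}(\lambda_0))$ with $|x_j|\leq3e^{-\eta n/2}$. Thus different $w$ give different $x$.

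Let $\lambda=\psi(x)$. Then $f_\lambda^{n_j}(c_j)=c_{\sigma(j)}$ for all $j$, so $f_\lambda$ is a center. We check that no earlier point $a_{j,s}(\lambda)$, $1\leq s<n_j$, is critical. For $s\leq t_j$ this follows from \eqref{eq:follow} and Proposition \ref{prop:typ}(a). For $t_j<s<n_j$, the point $a_{j,s}(\lambda)$ is within $C^me^{-\eta n/2}$ of $w'=f^{s-t_j}(w_j)$. The point $w'$ is mapped to a critical point by $f^k$, where $1\leq k=n_j-s<m$. By Proposition \ref{prop:typ}(a) and the Lipschitz bound for $f^k$, it is at distance at least $C^{-m}$ from $\Crit(f)$. Hence $f_\lambda$ has type $(\sigma,\bn)$.

By Corollary \ref{cor:open}, the map $f_\lambda$ satisfies condition (a) of Theorem \ref{thm:crit} for some $r\leq r_0$. Suppose that $J(f_\lambda)$ is not a carpet. Then some cluster contains two distinct attracting periodic points, and so do all its forward images. Every attracting periodic point has the form $a_{i,s}(\lambda)$ with $0\leq s<n_i$. After iterating, we may assume that the two points are $a_{j,t}(\lambda)$ with $t=m$ and $a_{i,s}(\lambda)$.

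If $s>n_i-2m$, we apply $f_\lambda^{2m}$. This replaces $t$ by $3m$ and $(i,s)$ by $(\sigma(i),s+2m-n_i)$. So we may assume that
\[
t\in\{m,3m\},\qquad0\leq s\leq n_i-2m .
\]
Suppose now that $i=j$ and $\ell=|t-s|<m$. Then $\ell\geq1$, and $f_\lambda^\ell$ maps the cluster into itself. So we may replace $s$ by $t+k\ell$, where $m\leq k\ell<2m$. In all cases we reach a pair to which Proposition \ref{prop:typ}(c) applies, with $s+\sqrt n\leq t_i$ and $t+\sqrt n\leq t_j$. By \eqref{eq:follow}, for some $u\leq\sqrt n$,
\[
\dist(a_{i,s+u}(\lambda),a_{j,t+u}(\lambda))>r_0-2/K>r/2 .
\]
These two points lie in one cluster, which contradicts Theorem \ref{thm:crit}.
\end{proof}

\subsection{Counting the carpets}

Cover $\EC$ by $O(\epsilon^{-2})$ disks of radius $\epsilon/4$. Choose a subordinate smooth partition of unity whose derivatives of order $k\leq2$ are $O(\epsilon^{-k})$. Taking products gives a partition of unity $\chi_\alpha(x)=\prod_j\chi_{\alpha,j}(x_j)$ on $\EC^N$, subordinate to $O(\epsilon^{-2N})$ polydisks $D_\alpha$. Let $2D_\alpha$ be the concentric polydisk of radius $\epsilon/2$. If $\Phi(\lambda_0)\in D_\alpha$, then the map $\psi$ of Lemma \ref{lem:section} is defined on $2D_\alpha$.

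\begin{lem}\label{lem:local}
Let $\lambda_0$ be typical and $n$ large. For every $\alpha$ with $\Phi(\lambda_0)\in D_\alpha$,
\begin{equation}\label{eq:local}
\sum_{x\,:\,\psi(x)\in Z^*(\sigma,\bn)}\chi_\alpha(x)\ \geq\ d^{|\bn|}\int\chi_\alpha\,\psi^*\mu\ -\ d^{Nm-m/4}.
\end{equation}
\end{lem}

\begin{proof}
Put $P=\prod_j\int\chi_{\alpha,j}\,d\mu_{\lambda_0}$. By Lemmas \ref{lem:pre} and \ref{lem:carpet}, the left side of \eqref{eq:local} is at least
\[
d^{Nm}\big(P-O(\epsilon^{-2}d^{-m/2})-O(\epsilon^{-1}e^{-\eta n/2})\big).
\]
On the other hand, \eqref{eq:T} and $\Phi\circ\psi=\mathrm{id}$ give
\[
d^{|\bn|-Nm}\,\psi^*\mu=\bigwedge_j\big(\omega(x_j)+dd^c\,g(\psi(x),x_j)\big).
\]
If we replace $\psi(x)$ by $\lambda_0$ on the right, we obtain the product of $N$ copies of $\mu_{\lambda_0}$. By \eqref{eq:follow} and H\"older continuity, this changes each potential by $O(e^{-\gamma\eta n})$ for some $\gamma>0$. Replace the factors one at a time, move $dd^c$ onto $\chi_\alpha$, and apply the Chern--Levine--Nirenberg inequality on $2D_\alpha$ rescaled to unit size. We get
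\[
d^{|\bn|}\int\chi_\alpha\,\psi^*\mu=d^{Nm}\big(P+O(e^{-\gamma\eta n})\big).
\]
Since $\log(1/\epsilon)=o(m)$ and $m=o(n)$, all the errors are $o(d^{Nm-m/4})$.
\end{proof}

\begin{prop}\label{prop:lower}
For every open set $O\subset\Lambda^\circ$,
\[
\liminf_{n\to\infty}\ d^{-|\bn|}\,\#\big(Z^*(\sigma,\bn)\cap O\big)\geq\mu(O).
\]
\end{prop}

\begin{proof}
Let $\mathcal S_\alpha$ be the set of holomorphic maps $\psi:2D_\alpha\to O$ that satisfy $\Phi\circ\psi=\mathrm{id}$ and \eqref{eq:local}. The map $\Phi$ is locally invertible on their images. So by the identity theorem, distinct elements of $\mathcal S_\alpha$ have disjoint images. Each of them gives an isolated preimage under $\Phi$ of the center of $D_\alpha$. By Proposition \ref{prop:upper},
\[
\#\mathcal S_\alpha\leq Cd^{|\bn|-Nm},
\]
where $C$ depends only on $d$. Define
\[
\Xi_n(\lambda)=\sum_\alpha\sum_{\psi\in\mathcal S_\alpha}\mathbf 1_{\psi(2D_\alpha)}(\lambda)\,\chi_\alpha(\Phi(\lambda)).
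\]
Then $0\leq\Xi_n\leq\mathbf 1_O$. By Lemmas \ref{lem:section} and \ref{lem:local}, every typical $\lambda_0\in O$ satisfies $\Xi_n(\lambda_0)=1$ for all large $n$. Hence $\liminf\int\Xi_n\,d\mu\geq\mu(O)$ by Fatou's lemma. Summing \eqref{eq:local} over all $\alpha$ and all $\psi\in\mathcal S_\alpha$ gives
\[
\#\big(Z^*(\sigma,\bn)\cap O\big)\geq\sum_{\lambda\in Z^*(\sigma,\bn)}\Xi_n(\lambda)\geq d^{|\bn|}\Big(\int\Xi_n\,d\mu-C\epsilon^{-2N}d^{-m/4}\Big).
\]
The last term in the parentheses tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:type}]
Let $Z(\sigma,\bn)\subset\Lambda$ be the solution set of the equations $a_{j,n_j}=c_{\sigma(j)}$. Its points are centers. They are isolated, because a hyperbolic component has only one center and a conjugacy class has finitely many representatives in $\Lambda$. Propositions \ref{prop:upper} and \ref{prop:lower} give
\begin{equation}\label{eq:squeeze}
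(\|\mu\|-o(1))\,d^{|\bn|}\leq\#Z^*(\sigma,\bn)\leq\#Z(\sigma,\bn)\leq(\|\mu\|+o(1))\,d^{|\bn|}.
\end{equation}
The sequence of types was arbitrary, so these estimates are uniform.

Every labelled center represented in $Z^*(\sigma,\bn)$ has exactly $d^3-d$ representatives there. Every other labelled center of this type has a representative in $Z(\sigma,\bn)\setminus Z^*(\sigma,\bn)$, and this set has $o(d^{|\bn|})$ points. Since $\|\mu\|=(d^3-d)m_d$, this proves (a) and (b).

By Proposition \ref{prop:lower} and \eqref{eq:squeeze}, the counting measure of $Z^*(\sigma,\bn)$ divided by $d^{|\bn|}$ converges weakly to $\mu$, without loss of mass. Projecting to $\MM_d$ gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X_n\subset\Lambda$ be the set of centers of depth at most $n$. Let $X_n^*$ consist of those in $\Lambda^\circ$ with carpet Julia sets. There are $N^N$ maps $\sigma$, and
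\[
\sum_{1\leq n_1,\dots,n_N\leq n}d^{|\bn|}\sim\Big(\frac d{d-1}\Big)^Nd^{Nn}.
\]
The terms with $\min n_j<n/2$ contribute only $O(d^{Nn-n/2})$ to this sum. The set $X_n$ is covered by the sets $Z(\sigma,\bn)$ with all $n_j\leq n$. The corresponding sets $Z^*(\sigma,\bn)$ are pairwise disjoint subsets of $X_n^*$. We use \eqref{eq:squeeze} with $\delta=1/2$ when $\min n_j\geq n/2$, and Proposition \ref{prop:upper} otherwise. This yields
\[
\#X_n^*\sim\#X_n\sim\|\mu\|\Big(\frac{Nd}{d-1}\Big)^Nd^{Nn}.
\]
A hyperbolic component whose center is represented in $X_n^*$ accounts for exactly $N!\,(d^3-d)$ points of $X_n^*$. Every other component counted by $H_d(n)$ accounts for at least one point of $X_n\setminus X_n^*$. Therefore
\[
\frac{\#X_n^*}{N!\,(d^3-d)}=S_d(n)+o(d^{Nn})=H_d(n)+o(d^{Nn}),
\]
and the left side is asymptotic to $\kappa_d\,d^{Nn}$.
\end{proof}

\end{document}
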